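\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{theoremd}{Theorem D}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\begin{document}
\title[The H\'enon map at the first bifurcation]{Equilibrium measures for the H\'enon map at the first bifurcation: all temperatures, without strong dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the real H\'enon map at the parameter where its horseshoe first develops a tangency. For every nonzero Jacobian other than $1$ and every $t\in\R$, we show that the geometric potential $-t\log J^u$ has a unique equilibrium measure. This measure has full support, mixes exponentially and satisfies the central limit theorem, and the pressure is real analytic on the whole line. The results persist when an arbitrary H\"older function is added to the potential.
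\end{abstract}
\maketitle

\section{Introduction}
On a hyperbolic horseshoe every H\"older potential has a unique equilibrium measure, and the pressure is analytic \cite{Bow}. It is natural to ask how much of this survives when a tangency appears inside the horseshoe. The basic example is the H\'enon family
$$f_{a,b}\colon(x,y)\mapsto(x^2-a-by,\,x),\qquad b\neq0,$$
whose Jacobian is $b$. Each $b$ has a \emph{first bifurcation parameter} $a^*(b)$. The map is a hyperbolic horseshoe exactly when $a>a^*(b)$, it has topological entropy $\log2$ exactly when $a\ge a^*(b)$, and it has an orbit of tangency when $a=a^*(b)$. In this generality the result is due to Arai and Ishii \cite{AI}. We put $f=f_{a^*(b),b}$. The proofs use only that $f$ has entropy $\log 2$ and is not hyperbolic.

The points with bounded orbits form the non-wandering set $\Omega$. Every $z\in\Omega$ has an \emph{unstable direction} $E^u_z$, which is exponentially contracted by backward iteration (see Sect.\ref{param}). For $|b|\le1$ this property determines it. The function $J^u(z)=\|D_zf|E^u_z\|$ is continuous away from one fixed point. We consider the class $\mathcal P$ of potentials
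$$\varphi=\phi-t\log J^u,\qquad \phi\colon\Omega\to\R\ \text{H\"older continuous},\quad t\in\R,$$
where the pair $(\phi,t)$ is part of the data. It contains the geometric potentials $\varphi_t=-t\log J^u$. On the space $\mathcal M(f)$ of invariant probability measures put
$$F_\varphi(\mu)=h(\mu)+\mu(\varphi),\qquad P(\varphi)=\sup F_\varphi,\qquad P(t)=P(\varphi_t),$$
where $h$ is the entropy and $\mu(\varphi)=\int\varphi\,d\mu$. A measure attaining the supremum is an \emph{equilibrium measure}.

Senti and Takahasi \cite{ST2}, continuing \cite{ST1}, proved that $\varphi_t$ has a unique equilibrium measure for all $t$ in a given bounded interval $I\subset(-1,\infty)$, provided $|b|$ is smaller than a constant depending on $I$. (Their maps are linearly conjugate to those above.) We remove the restrictions on $t$ and the smallness of $b$.

\begin{theorema}
Let $b\in\R\setminus\{0,1\}$. Every $\varphi\in\mathcal P$ has a unique equilibrium measure $\mu_\varphi$, and its support is $\Omega$. In particular this holds for $\varphi_t$, for all $t\in\R$.
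\end{theorema}

Let us compare this with what has been proved since \cite{ST2}. Takahasi \cite{T1} obtained existence for all $t$ when $b$ is small and positive, and asked for uniqueness for all $t$, including the orientation reversing case. Theorem A answers this question for the H\'enon family. Buzzi, Crovisier and Sarig \cite{BCS1} proved a general uniqueness theorem for hyperbolic equilibrium measures in a homoclinic class of a surface diffeomorphism. It does not give existence, which is the main difficulty here because $F_{\varphi_t}$ is not upper semicontinuous for $t>0$. The results of \cite{ST2,T1} also cover non-polynomial perturbations of the family, whereas ours do not.

The next theorem excludes phase transitions.

\begin{theoremb}
Let $b\in\R\setminus\{0,1\}$. For all $\varphi,\varphi'\in\mathcal P$ the function $s\mapsto P(\varphi+s\varphi')$ is real analytic on $\R$. The function $t\mapsto P(t)$ is real analytic and strictly convex on $\R$.
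\end{theoremb}

For small $|b|$, the absence of a freezing transition at negative $t$ was shown in \cite{T2}. The closest analogue of Theorems A and B is due to Leplaideur \cite{Lep}, who treated the potentials $\varphi_t$ for certain model horseshoes with three branches and a homoclinic tangency. These models do not include H\'enon maps.

We also obtain statistical properties, which were established in \cite{ST2} in the range of $t$ and $b$ considered there.

\begin{theoremc}
Let $b\in\R\setminus\{0,1\}$, $\varphi\in\mathcal P$ and $\mu=\mu_\varphi$. For H\"older functions $g,g'$ on $\Omega$:
\begin{itemize}
\item[(1)] $|\mu((g\circ f^n)g')-\mu(g)\mu(g')|=O(\vartheta^n)$, where $\vartheta<1$ depends only on $b$, $\varphi$ and the H\"older exponents;
\item[(2)] $n^{-1/2}\sum_{i=0}^{n-1}(g\circ f^i-\mu(g))$ converges in distribution to a centered, possibly degenerate, normal law.
\end{itemize}
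\end{theoremc}

For general surface diffeomorphisms, properties of this kind follow from strong positive recurrence \cite{BCS2}. Luo and Yang \cite{LY} verified that condition, in the $C^\infty$ case, for H\"older potentials whose oscillation is less than the topological entropy. Our potentials need not be continuous, and their oscillation is arbitrary.

For $b=1$ our result is partial. In this case let $q$ be the fixed point with positive eigenvalues, and $\chi^u_q$ the logarithm of the larger one. For any $b$, let $t^u>0$ be the unique zero of $P(t)$.

\begin{theoremd}
Let $b=1$. Every $\varphi\in\mathcal P$ has at most one equilibrium measure. If $P(\varphi)>\phi(q)-t\chi^u_q/2$, then the conclusions of Theorems A and C hold for $\varphi$, and $s\mapsto P(\varphi+s\varphi')$ is analytic near $0$ for each $\varphi'\in\mathcal P$. The inequality holds whenever $t\le0$, and for $\varphi_t$ whenever $t\le t^u$.
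\end{theoremd}

We do not know whether a phase transition occurs at some $t>t^u$ when $b=1$. The unstable dimension of an ergodic measure $\mu$ equals $h(\mu)/\mu(\log J^u)$ \cite{LeY}. Hence, for every $b\ne0$, $\mu_{\varphi_{t^u}}$ is the only ergodic measure of maximal unstable dimension. This extends \cite[Theorem C]{ST2}.

The arguments of \cite{ST1,ST2,T1} treat $f$ as a perturbation of a one-dimensional map. We rely instead on the compact family of entire curves which Bedford and Smillie \cite{BS8,BS} attached to real H\'enon maps of maximal entropy. On this family the unstable Lyapunov exponent becomes the integral of a continuous function. Using this for both $f$ and $f^{-1}$, we bound the drop of the exponent in a weak limit of measures. For small $b>0$ the bound is the one in \cite{T1}. For $b<0$ it involves the masses of both fixed points, and this is what allows us to handle the heteroclinic tangency.

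The bound singles out one value $P_*(\varphi)$ at which compactness can fail. We show $P(\varphi)>P_*(\varphi)$ by building horseshoes near the tangency with arbitrarily many branches and a bounded loss per return. The idea of such horseshoes comes from Makarov and Smirnov \cite{MS}, and was used for homoclinic tangencies in \cite{Lep,T1}. Finally, as in \cite{PSZ,ST2}, we pass to a countable full shift by an inducing scheme. Our inducing domain is cut out by the Green functions, like a puzzle piece of a polynomial. It is both compact and open, so exponential tails follow from a compactness argument, in the spirit of \cite{BCS2}, with no counting of branches.

There are three further sections. Sect.2 collects the results we quote and bounds the drop of the exponent. The inducing scheme is built in Sect.3, and the theorems are proved in Sect.4. The construction of the horseshoes is left to the appendix.

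\section{Symbolic and complex analytic tools}
We write $\D_r$ for the open disc of radius $r$ about $0\in\C$, and $C$ for positive constants whose value may change.

\subsection{Equilibrium measures for countable full shifts}
Let $\sigma$ be the shift on $S^\Z$, where $S$ is finite or countable, and let $[J]=\{\underline a\colon a_0=J\}$. Call $\Phi\colon S^\Z\to\R$ \emph{H\"older} if there are $C>0$ and $\vartheta<1$ such that $|\Phi(\underline a)-\Phi(\underline a')|\le C\vartheta^k$ whenever $k\ge0$ and $a_i=a'_i$ for $|i|\le k$. Put $Z(\Phi)=\sum_{J\in S}\sup_{[J]}e^\Phi$. The Gurevich pressure $P_G(\Phi)$ is the supremum of $h(\nu)+\nu(\Phi)$ over the invariant probability measures which use finitely many symbols.

The following is contained in \cite[Chapter 2]{MU} and \cite{BuS,Sar}. See \cite{PSZ} for the passage from one-sided to two-sided shifts.

\begin{prop}\label{shift}
Let $\Phi$ be H\"older. Then $P_G(\Phi)<\infty$ if and only if $Z(\Phi)<\infty$. In this case:
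\begin{itemize}
\item[(a)] $\Phi$ has a unique invariant Gibbs measure $\nu_\Phi$. It has full support, it satisfies $\nu_\Phi[J]\le C\sup_{[J]}e^\Phi$, and the logarithm of the Jacobian of its one-sided factor is H\"older;
\item[(b)] every invariant probability $\nu$ with $\Phi\in L^1(\nu)$ satisfies $h(\nu)+\nu(\Phi)\le P_G(\Phi)$, and equality implies $\nu=\nu_\Phi$;
\item[(c)] if $\Phi_1,\Phi_2$ are H\"older and $P_G(\Phi+s_1\Phi_1+s_2\Phi_2)$ is finite for $(s_1,s_2)$ near $0$, then it is real analytic near $0$, with partial derivatives $\nu_\Phi(\Phi_i)$ at $0$.
\end{itemize}
\end{prop}

\subsection{Parametrized unstable manifolds}\label{param}
Extend $f$ to $\C^2$. The Green functions $G^\pm=\lim2^{-n}\log^+|f^{\pm n}|$ are continuous and plurisubharmonic, and $G^\pm\circ f^{\pm1}=2G^\pm$. They vanish exactly at the points with bounded forward, respectively backward, orbit. Since the real map has entropy $\log2$, the following holds by \cite{BLS,BS3,BS}.

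\begin{itemize}
\item[(H1)] The set $\{G^+=G^-=0\}\subset\C^2$ is real and equals $\Omega$. It is a Cantor set on which $f$ is topologically mixing. Periodic points are dense in it and are all saddles. For any saddles $o,o'$, the transverse intersections of $W^u(o)$ and $W^s(o')$ are dense in $\Omega$.
\end{itemize}

The complex unstable manifold of a saddle $o$ is the image of an injective holomorphic immersion $\psi\colon\C\to\C^2$ with
$$\psi(0)=o,\qquad\psi(\R)\subset\R^2,\qquad\max_{|\zeta|\le1}G^+(\psi(\zeta))=1.$$
It is unique up to $\zeta\mapsto-\zeta$, and $f$ is linear in these parameters. Let $\Psi^u$ be the closure of the set of all these maps under locally uniform convergence. Note that $G^-\circ\psi=0$ for $\psi\in\Psi^u$. Define $\Psi^s$ in the same way from $f^{-1}$ and $G^-$.

As $f$ is not hyperbolic, Bedford and Smillie provide fixed points $p,q$ with the properties below; see \cite[Theorems 2 and 3, and \S\S1--5]{BS}, which builds on \cite{BS8}. In their terminology $p$ is the stably one-sided point and $q$ the unstably one-sided point, and the singular set consists of one-sided periodic points.

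\begin{itemize}
\item[(H2)] $W^u(p)$ and $W^s(q)$ have a quadratic tangency. We have $p=q$ if $b>0$, and $p\neq q$ if $b<0$.
\item[(H3)] $\Psi^u$ is compact. If $\psi\in\Psi^u$ and $\psi'(0)=0$, then $\psi(0)=q$ and $\psi''(0)\ne0$. The line spanned by the first nonzero derivative of $\psi$ at $0$ depends only on $z=\psi(0)$, and is denoted by $E^u_z$. The same holds for $\Psi^s$, with $p$ and $E^s_z$ in place of $q$ and $E^u_z$.
\end{itemize}

By compactness, $\psi\mapsto\psi(0)$ maps $\Psi^u$ onto $\Omega$, and $E^u$ is continuous on $\Omega\setminus\{q\}$.

We recall from \cite{BS8} how $f$ acts on $\Psi^u$. The function $r\mapsto\max_{|\zeta|\le r}G^+(\psi(\zeta))$ is continuous, vanishes at $0$ and is convex in $\log r$. So it is strictly increasing where positive, and takes the value $1/2$ at a single point $1/\lambda(\psi)\in(0,1)$. The function $\lambda$ is continuous, hence $\kappa:=\min\lambda>1$. The formula $\hat f\psi(\zeta)=f(\psi(\zeta/\lambda(\psi)))$ permutes the parametrizations at saddles and defines a homeomorphism $\hat f$ of $\Psi^u$. For $n\ge0$,
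\begin{equation}\label{lin}
f^n(\psi(\zeta))=(\hat f^n\psi)(\lambda_n\zeta),\qquad\lambda_n=\prod_{i=0}^{n-1}\lambda(\hat f^i\psi)\ge\kappa^n.
\end{equation}
In particular $E^u$ is invariant and is exponentially contracted by backward iteration. We decrease $\kappa$ so that it serves for $f^{-1}$ and $\Psi^s$ as well.

\subsection{Lyapunov exponents of limit measures}
For $\mu\in\mathcal M(f)$ put
$$\lambda^u(\mu)=\mu(\log J^u),\qquad\lambda^s(\mu)=-\mu(\log\|Df|E^s\|).$$
For a fixed point $o$ write $\chi^u_o=\lambda^u(\delta_o)$ and $\chi^s_o=\lambda^s(\delta_o)$.

A \emph{lift} of $\mu$ is an $\hat f$-invariant probability measure on $\Psi^u$ which projects to $\mu$. The set $\Sigma=\{\psi\in\Psi^u\colon\psi'(0)=0\}$ is invariant and lies over $q$. Lifts exist by compactness. Moreover every $\mu$ has a lift giving no mass to $\Sigma$: this is automatic if $\mu\{q\}=0$, and $\delta_q$ lifts to the two injective parametrizations of $W^u(q)$.

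\begin{lemma}\label{lift}
If $\hat\mu$ is a lift of $\mu$, then $\hat\mu(\log\lambda)=\lambda^u(\mu)-\frac12\chi^u_q\,\hat\mu(\Sigma)$.
\end{lemma}
\begin{proof}
Let $g(\psi)$ be $\log|\psi'(0)|$ off $\Sigma$, and $\log|\psi''(0)|$ on $\Sigma$. Differentiating \eqref{lin} once or twice gives
$$g(\hat f\psi)-g(\psi)=\begin{cases}\log J^u(\psi(0))-\log\lambda(\psi)&\text{off }\Sigma,\\ \chi^u_q-2\log\lambda(\psi)&\text{on }\Sigma.\end{cases}$$
A bounded function of the form $g\circ\hat f-g$ has integral zero over every invariant set, by the ergodic theorem and Poincar\'e recurrence. Integrate over $\Sigma$ and over its complement.
\end{proof}

It follows that $\lambda^u(\mu)\ge\log\kappa$, and likewise $\lambda^s(\mu)\ge\log\kappa$, for every $\mu$. So $E^u$ and $E^s$ are the two Oseledets directions. They are distinct almost everywhere, and
\begin{equation}\label{sum}
\lambda^u(\mu)-\lambda^s(\mu)=\log|b|.
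\end{equation}

\begin{prop}\label{drop}
If $\mu_n\to\mu$ in $\mathcal M(f)$ and $\lambda^u(\mu_n)\to\ell$, then
$$0\le\lambda^u(\mu)-\ell\le\tfrac12\min\bigl\{\chi^u_q\,\mu\{q\},\ \chi^s_p\,\mu\{p\}\bigr\}.$$
\end{prop}
\begin{proof}
Take lifts $\hat\mu_n$ with $\hat\mu_n(\Sigma)=0$. A subsequence converges to a lift $\hat\mu$ of $\mu$. Since $\lambda$ is continuous, Lemma \ref{lift} gives $\lambda^u(\mu)-\ell=\frac12\chi^u_q\hat\mu(\Sigma)$, and $0\le\hat\mu(\Sigma)\le\mu\{q\}$. The same argument for $f^{-1}$ bounds $\lambda^s(\mu)-\lim\lambda^s(\mu_n)$ by $\frac12\chi^s_p\mu\{p\}$. The two differences are equal by \eqref{sum}.
\end{proof}

\section{Construction of an inducing scheme}
We first state the properties of the scheme. Local leaves are introduced in Sect.\ref{leaves}, the inducing domain is defined in Sect.\ref{domain}, and the properties are verified in Sect.\ref{verify}.

\subsection{The inducing scheme}
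Call $z\in\Omega$ \emph{regular} if it is not periodic and $E^u_z\ne E^s_z$. An ergodic measure which is not carried by a periodic orbit gives full mass to the regular points.

Given $X\subset\Omega$, let $\tau$ be the first return time to $X$ and $F=f^\tau$ the first return map. Let $X_\infty$ be the set of points of $X$ which return infinitely often in both time directions. The induced potential is $\overline\varphi=\sum_{i=0}^{\tau-1}\varphi\circ f^i$.

\begin{prop}\label{scheme}
Every regular point $z_0$ has a compact open neighborhood $X$ in $\Omega$ such that $\{x\in X\colon\tau(x)<\infty\}$ has a partition $S$ with the following properties:
\begin{itemize}
\item[(P1)] {\rm(Return times)} $\tau$ is constant on each $J\in S$, each value is taken on finitely many $J$, and the values have greatest common divisor $1$;
\item[(P2)] {\rm(Contraction)} if $F^jx$ and $F^jx'$ lie in the same $J_j\in S$ for $0\le j<k$, and $n=\sum_{j<k}\tau(J_j)$, then $|f^ix-f^ix'|\le C\kappa^{-\min\{i,n-i\}}$ for $0\le i\le n$;
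\item[(P3)] {\rm(Coding)} there is a continuous bijection $\pi\colon S^\Z\to X_\infty$ with $\pi(\underline a)\in a_0$ and $F\circ\pi=\pi\circ\sigma$;
\item[(P4)] {\rm(Distortion)} $\overline\varphi\circ\pi$ is H\"older for every $\varphi\in\mathcal P$.
\end{itemize}
\end{prop}

\subsection{Local leaves}\label{leaves}
Choose real affine coordinates centered at $z_0$ in which $E^u_{z_0}$ is horizontal and $E^s_{z_0}$ is vertical. Since $z_0\ne q$, (H3) gives $c,\rho>0$ such that every $\psi=(\psi_1,\psi_2)\in\Psi^u$ with $\psi(0)$ close enough to $z_0$ satisfies
$$|\psi_1'(0)|\ge c,\qquad|\psi_1'-\psi_1'(0)|\le c/2,\qquad|\psi_2'|\le c/20\quad\text{on }\D_\rho.$$
Then $|\psi_1(\zeta)-\psi_1(\zeta')|\ge(c/2)|\zeta-\zeta'|$ on $\D_\rho$. Fix a small $r<c\rho/6$ and put $U_0=\Omega\cap\D_r^2$. If $\psi(0)\in U_0$, then $\psi(\D_\rho)$ contains the graph of a holomorphic function $g_\psi$ on $\D_{2r}$. This graph passes through $\psi(0)$, and $g_\psi$ is real on the real axis and satisfies $|g_\psi'|\le1/10$.

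\begin{lemma}\label{holder}
Two such graphs are equal or disjoint. There is $\beta>0$ such that
$$|g_\psi-g_{\tilde\psi}|+|g'_\psi-g'_{\tilde\psi}|\le C|\psi(0)-\tilde\psi(0)|^\beta\quad\text{on }\D_r.$$
\end{lemma}
\begin{proof}
Unstable manifolds of saddles are injectively immersed and pairwise disjoint. So the first claim holds for parametrizations at saddles, and it passes to limits by Hurwitz's theorem.

If $g=g_\psi-g_{\tilde\psi}$ is not identically zero, then $\log(3r/|g|)$ is a positive harmonic function on $\D_{2r}$. At $\psi_1(0)\in\D_r$ we have $|g|\le C|\psi(0)-\tilde\psi(0)|$. Harnack's inequality gives the stated bound for $g$ on $\D_{3r/2}$, and Cauchy's estimate gives it for $g'$ on $\D_r$.
\end{proof}

The graph therefore depends only on $x=\psi(0)$. Its real part is the \emph{unstable leaf} $\gamma^u(x)$. For some uniform $\rho'>0$,
\begin{equation}\label{size}
\psi((-\rho',\rho'))\subset\gamma^u(x)\subset\psi((-\rho,\rho)).
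\end{equation}
The nearly vertical \emph{stable leaves} $\gamma^s(x)$, $x\in U_0$, are defined from $\Psi^s$ with the same $r$. Each statement of this section has a counterpart for $f^{-1}$, with the roles of the two families exchanged, and we use both. By Lemma \ref{holder}, $E^u$ and $E^s$ are H\"older continuous on $U_0$.

\begin{lemma}\label{contract}
There is $n_0$ such that the following holds for $x\in U_0$.
\begin{itemize}
\item[(a)] $|f^{-i}z-f^{-i}w|\le C\kappa^{-i}|z-w|$ for $z,w\in\gamma^u(x)$ and $i\ge0$.
\item[(b)] If $n\ge n_0$ and $f^nx\in U_0$, then $f^{-n}\gamma^u(f^nx)$ is an open subarc of $\gamma^u(x)$. For $z$ in this subarc,
$$\left|\log\frac{\|D_zf^n|T_z\gamma^u(x)\|}{\|D_xf^n|E^u_x\|}\right|\le C|f^nz-f^nx|.$$
\end{itemize}
\end{lemma}
\begin{proof}
The first two derivatives of the elements of $\Psi^u$ are uniformly bounded on $\D_\rho$. So (a) follows from \eqref{lin}. The inclusion in (b) follows from \eqref{lin} and \eqref{size} once $\kappa^{-n_0}\rho<\rho'$. Write $x=\psi(0)$ and $z=\psi(\zeta)$ with $|\lambda_n\zeta|<\rho$. Then
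$$\|D_zf^n|T_z\gamma^u(x)\|=\lambda_n\,|(\hat f^n\psi)'(\lambda_n\zeta)|\,/\,|\psi'(\zeta)|.$$
Both derivatives are bounded away from zero, and $|\zeta|\le|\lambda_n\zeta|\le C|f^nz-f^nx|$. Compare with the value at $\zeta=0$.
\end{proof}

For $x,y\in U_0$, the slope bounds show that $\gamma^s(x)$ and $\gamma^u(y)$ meet in exactly one point $[x,y]$. Both Green functions vanish there, so $[x,y]\in\Omega$. Let $u(x)$ be the intercept of $\gamma^s(x)$ on the horizontal axis, and $s(x)$ that of $\gamma^u(x)$ on the vertical axis. These functions are continuous and together determine $x$. Put
$$U=\{x\in U_0\colon|u(x)|<r/2,\ |s(x)|<r/2\}.$$
If $x,y\in U$, both coordinates of $[x,y]$ have modulus at most $5r/9$. Hence $[x,y]\in U$, with $u([x,y])=u(x)$ and $s([x,y])=s(y)$.

Between two visits to $U$ an orbit may pass arbitrarily close to the tangency. The next lemma shows that the product structure is nevertheless preserved.

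\begin{lemma}\label{commute}
Let $n\ge n_0$, $y\in\gamma^s(x)$, $z\in\gamma^u(x)$ and $v=[z,y]$. Assume that $x,y,z,v$ and their $f^n$-images lie in $U$, and that $f^nz\in\gamma^u(f^nx)$. Then $f^nv=[f^nz,f^ny]$.
\end{lemma}
\begin{proof}
By Lemma \ref{contract}(b), $f^n$ embeds $\gamma^s(x)$ in $\gamma^s(f^nx)$ and $\gamma^s(z)$ in $\gamma^s(f^nz)$. It remains to show that $\gamma^u(f^nv)=\gamma^u(f^ny)$.

Orient unstable leaves to the right and stable leaves upward. The map $f^{-n}\colon\gamma^u(f^nx)\to\gamma^u(x)$ is monotone, so $Df^n$ acts on $E^u$ with the same sign at $x$ and $z$. Since $\det Df^n$ is constant, the same is true for $E^s$. The two embeddings above are thus both increasing or both decreasing. Unstable leaves are ordered by height, and every stable leaf crosses them in this order. Hence $\gamma^u(f^ny)$ and $\gamma^u(f^nv)$ lie on the same side of $\gamma^u(f^nx)$.

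The hypotheses are symmetric in the pairs $(x,y)$ and $(z,v)$. So we may assume that $\gamma^u(f^nv)$ lies weakly between $\gamma^u(f^nx)$ and $\gamma^u(f^ny)$. It then meets the arc of $\gamma^s(f^nx)$ from $f^nx$ to $f^ny$ at a point $w$. This arc lies in $f^n\gamma^s(x)$, so Lemma \ref{contract}(b) gives $f^{-n}w\in\gamma^s(x)\cap\gamma^u(v)=\{y\}$. Thus $f^ny=w\in\gamma^u(f^nv)$.
\end{proof}

\subsection{The inducing domain}\label{domain}
For $x,z\in U$ let $d^u(x,z)$ be the supremum of $G^+$ over the arcs of $\gamma^u(y)$ from $[x,y]$ to $[z,y]$, for all $y\in U$. It depends only on $u(x)$ and $u(z)$, and has three properties.
\begin{itemize}
\item $d^u(x,z')\le\max\{d^u(x,z),d^u(z,z')\}$, because each arc for $(x,z')$ is covered by the arcs for $(x,z)$ and $(z,z')$.
\item $d^u(x,z)\to0$ as $z\to x$. Indeed the arcs shrink uniformly by Lemma \ref{holder}, and $G^+$ vanishes at their endpoints.
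\item If $d^u(x,z_0)\to0$, then $u(x)\to0$. Otherwise $G^+$ would vanish on a subarc of $\gamma^u(z_0)$, and this arc would lie in the Cantor set $\Omega$.
\end{itemize}
Define $d^s$ likewise from $G^-$ and the stable leaves, and put
$$X=\{x\in U\colon d^u(x,z_0)<\varepsilon,\ d^s(x,z_0)<\varepsilon\}.$$
This set is open and closed in $U$, is closed under $[\cdot,\cdot]$, and shrinks to $z_0$ as $\varepsilon\to0$.

Choose $\delta>0$ with $\Omega\cap B(z_0,2\delta)\subset U$. Increase $n_0$ so that $f^n\gamma^s(x)$ and $f^{-n}\gamma^u(x)$ have diameter less than $\delta$ for $n\ge n_0$ and $x\in U_0$. Since $z_0$ is not periodic, we can fix $\varepsilon$ so that $X\subset B(z_0,\delta)$ and $\tau\ge n_0$ on $X$. Then $X$ is compact and open in $\Omega$, and $(u,s)$ identifies it with a product $X^u\times X^s$. Write $W^u_X(x)=\gamma^u(x)\cap X$ and $W^s_X(x)=\gamma^s(x)\cap X$.

\begin{lemma}\label{markov}
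If $n>0$ and $x,f^nx\in X$, then
$$f^{-n}W^u_X(f^nx)\subset W^u_X(x)\quad\text{and}\quad f^nW^s_X(x)\subset W^s_X(f^nx).$$
\end{lemma}
\begin{proof}
By symmetry it is enough to prove the first inclusion. Let $f^nz\in W^u_X(f^nx)$. Then $z\in\gamma^u(x)$, and $z\in U$ by the choice of $\delta$ and $n_0$. For the same reason $f^ny$ and $f^n[z,y]$ lie in $U$ for every $y\in\gamma^s(x)\cap U$. Lemma \ref{commute} gives $f^n[z,y]=[f^nz,f^ny]$.

By Lemma \ref{contract}(b), $f^{-n}$ maps the unstable arc from $f^ny$ to $[f^nz,f^ny]$ onto the unstable arc from $y$ to $[z,y]$. The latter arcs are exactly those which define $d^u(x,z)$. Since $G^+\circ f^n=2^nG^+$, we get
$$d^u(x,z)\le2^{-n}d^u(f^nx,f^nz)<\varepsilon.$$
Hence $d^u(z,z_0)<\varepsilon$. As $s(z)=s(x)$, we conclude that $z\in X$.
\end{proof}

\subsection{Proof of Proposition \ref{scheme}}\label{verify}
For $x\in X$ with $\tau(x)=n<\infty$ put
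$$J(x)=\{[z,y]\colon z\in f^{-n}W^u_X(f^nx),\ y\in W^s_X(x)\}.$$
By Lemma \ref{markov}, points of $X$ on one stable leaf have the same forward return times, and points on one unstable leaf have the same backward return times. Hence $\tau=n$ on $J=J(x)$. Lemma \ref{commute} gives $F[z,y]=[Fz,Fy]$ for $z,y$ as above. In product coordinates this says that
\begin{equation}\label{product}
J=J^u\times X^s,\qquad F|J=F^u_J\times F^s_J,
\end{equation}
where $F^u_J\colon J^u\to X^u$ is a homeomorphism and $F^s_J\colon X^s\to X^s$ is a continuous injection. In particular $J$ is compact, and $J(x')=J$ for all $x'\in J$. So the sets $J(x)$ form a partition, which we take as $S$.

\medskip\noindent{\it Proof of (P1).}
Let $x'\in X$ be close to $x$. Then $[x',x]$ lies in the open arc $f^{-n}\gamma^u(f^nx)$, and its $f^n$-image lies in the open set $X$. So $x'\in J(x)$, and $J(x)$ is open. The set $\{\tau=n\}$ is compact, so it contains finitely many elements of $S$. By topological mixing every large integer is a sum of values of $\tau$.

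\medskip\noindent{\it Proof of (P2).}
Put $y=[x,x']$. By \eqref{product}, $F^ky=[F^kx,F^kx']$. Lemma \ref{contract}(a) gives $|f^iy-f^ix|\le C\kappa^{-i}$ and $|f^iy-f^ix'|\le C\kappa^{-(n-i)}$.

\medskip\noindent{\it Proof of (P3).}
Given $\underline a\in S^\Z$, the sets $\{x\colon F^ix\in a_i\text{ for }|i|\le k\}$ are nested, and they are nonempty and compact by \eqref{product}. Their diameters are at most $C\kappa^{-k}$ by (P2). Let $\pi(\underline a)$ be their common point. Each point of $X_\infty$ has exactly one itinerary, so $\pi$ is a continuous bijection.

\medskip\noindent{\it Proof of (P4).}
Let $x,x'\in X_\infty$ have the same symbols for $|i|\le k$, and let $n=\tau(x)$. By (P2),
$$|f^ix-f^ix'|\le C\kappa^{-k}\kappa^{-\min\{i,n-i\}}\qquad(0\le i\le n).$$
Summing over $i$ settles the case of a H\"older function $\phi$.

It remains to treat $L(x)=\log\|D_xf^n|E^u_x\|$. The point $y=[x,x']$ has the same symbols as $x$ and $x'$ for $|i|\le k$, so the last estimate applies to any two of these three points. Lemma \ref{contract}(b) gives $|L(y)-L(x')|\le C\kappa^{-k}$. Let $\omega$ be the sine of the angle between $E^u$ and $E^s$. It is H\"older and bounded away from zero on $X$, and
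$$L(x)=n\log|b|-\log\|D_xf^n|E^s_x\|+\log\omega(x)-\log\omega(f^nx).$$
The stable version of Lemma \ref{contract}(b) now gives $|L(x)-L(y)|\le C\kappa^{-\beta k}$, where we may assume $\beta\le1$. \qed

\section{Proofs of the theorems}
The inverse of $f_{a,b}$ is affinely conjugate to $f_{a/b^2,1/b}$. By \eqref{sum}, passing from $f$ to $f^{-1}$ with the same pair $(\phi,t)$ changes $F_\varphi$ by the constant $t\log|b|$. We may therefore assume from now on that $0<|b|\le1$.

\subsection{Uniqueness of equilibrium measures}
Fix $\varphi\in\mathcal P$.

\begin{lemma}\label{periodic}
If $\mu$ is carried by a periodic orbit, then $F_\varphi(\mu)<P(\varphi)$.
\end{lemma}
\begin{proof}
The orbit has a transverse homoclinic point by (H1). So it lies in an infinite, transitive, locally maximal hyperbolic set $K\subset\Omega$. On $K$ the field $E^u$ is the unstable bundle, and $\varphi|K$ is H\"older. The unique equilibrium measure of $\varphi|K$ has support $K$ \cite{Bow}, so it is not $\mu$.
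\end{proof}

Given a scheme as in Proposition \ref{scheme}, put $\Phi=\overline{\varphi-P(\varphi)}\circ\pi$, and regard $\tau$ as a function on $S^\Z$. Note that $|\Phi|\le C\tau$. A $\sigma$-invariant probability $\nu$ with $\nu(\tau)<\infty$ defines
$$\mathcal L(\nu)=\frac1{\nu(\tau)}\sum_{i\ge0}(f^i\circ\pi)_*(\nu|\{\tau>i\})\in\mathcal M(f).$$
Since $\tau$ is a first return time, the formulas of Kac and Abramov give
\begin{equation}\label{abramov}
\mathcal L(\nu)(X)=\frac1{\nu(\tau)},\qquad h(\nu)+\nu(\Phi)=\nu(\tau)\bigl(F_\varphi(\mathcal L(\nu))-P(\varphi)\bigr).
\end{equation}
Every ergodic $\mu$ with $\mu(X)>0$ has the form $\mathcal L(\nu)$, where $\pi_*\nu$ is the normalized restriction of $\mu$ to $X$.

\begin{prop}\label{unique}
The potential $\varphi$ has at most one equilibrium measure. If it has one, then this measure has support $\Omega$. Moreover, for every scheme in Proposition \ref{scheme}, $P_G(\Phi)=0$ and the measure equals $\mathcal L(\nu_\Phi)$.
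\end{prop}
\begin{proof}
For any scheme, \eqref{abramov} gives $P_G(\Phi)\le0$. Suppose that $\mu$ is an ergodic equilibrium measure with $\mu(X)>0$, and write $\mu=\mathcal L(\nu)$. Then $h(\nu)+\nu(\Phi)=0$. Proposition \ref{shift}(b) yields $P_G(\Phi)=0$ and $\nu=\nu_\Phi$. So the support of $\mu$ contains $X_\infty$, which contains the periodic points in $X$ and is thus dense in $X$. By transitivity the support is $\Omega$.

Now let $\mu$ be any ergodic equilibrium measure. By Lemma \ref{periodic} its support contains a regular point. The scheme built at this point has $\mu(X)>0$, so $\mu$ has full support. Hence $\mu(X)>0$ for every scheme, and the first paragraph determines $\mu$. Finally, almost every ergodic component of an equilibrium measure is an equilibrium measure.
\end{proof}

\subsection{A pressure gap and existence}
Put $\theta=0$ if $b>0$, and $\theta=\chi^u_q/(\chi^u_q+\chi^s_p)$ if $b<0$. Define
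$$\delta_*=\theta\delta_p+(1-\theta)\delta_q,\qquad\lambda_*=\theta\chi^u_p+\tfrac12(1-\theta)\chi^u_q,\qquad P_*(\varphi)=\delta_*(\phi)-t\lambda_*.$$
Observe that $\lambda^u(\delta_*)-\lambda_*=\frac12(1-\theta)\chi^u_q>0$. We say that $\varphi$ \emph{has a gap} if $P(\varphi)>P_*(\varphi)$. The next lemma is proved in the appendix.

\begin{lemma}\label{horseshoe}
Let $b\ne1$ and let $\phi$ be H\"older. There is $C>0$ with the following property. For every $M\ge1$ and all sufficiently large $N$, there are $\mu\in\mathcal M(f)$ and $R\ge N$ such that
$$h(\mu)\ge\frac{\log M}R,\qquad\lambda^u(\mu)\le\lambda_*+\frac CR,\qquad|\mu(\phi)-\delta_*(\phi)|\le\frac CR.$$
\end{lemma}

\begin{cor}\label{gap}
If $t\le0$ or $b\ne1$, then $\varphi$ has a gap.
\end{cor}
\begin{proof}
If $t\le0$, then $P_*(\varphi)\le F_\varphi(\delta_*)<P(\varphi)$ by Lemma \ref{periodic}. If $t>0$ and $b\ne1$, the measure in Lemma \ref{horseshoe} satisfies
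$$F_\varphi(\mu)\ge P_*(\varphi)+\frac{\log M-C(1+t)}R.$$
Take $M>e^{C(1+t)}$.
\end{proof}

\begin{prop}\label{compact}
Assume that $\varphi$ has a gap. If $\mu_n\to\mu$ and $F_\varphi(\mu_n)\to P(\varphi)$, then $\mu$ is an equilibrium measure.
\end{prop}
\begin{proof}
Entropy is upper semicontinuous on $\mathcal M(f)$. This is Newhouse's theorem \cite{New}, applied to a $C^\infty$ diffeomorphism of the sphere which agrees with $f$ near $\Omega$. Passing to a subsequence, assume $\lambda^u(\mu_n)\to\ell$. Then
\begin{equation}\label{usc}
P(\varphi)\le F_\varphi(\mu)+t(\lambda^u(\mu)-\ell).
\end{equation}
If $t\le0$, Proposition \ref{drop} finishes the proof.

Let $t>0$, and let $w\in[0,1]$ be the largest number with $\mu\ge w\delta_*$. If $b>0$, then $w=\mu\{q\}$. If $b<0$, then $\theta\chi^s_p=(1-\theta)\chi^u_q$, and so
$$w(1-\theta)\chi^u_q=\min\{\chi^u_q\mu\{q\},\chi^s_p\mu\{p\}\}.$$
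In both cases Proposition \ref{drop} gives $\lambda^u(\mu)-\ell\le w(\lambda^u(\delta_*)-\lambda_*)$. Since $F_\varphi$ is affine, $F_\varphi(\mu)\le wF_\varphi(\delta_*)+(1-w)P(\varphi)$. Substituting both bounds into \eqref{usc}, we obtain
$$P(\varphi)\le wP_*(\varphi)+(1-w)P(\varphi).$$
The gap forces $w=0$. Then $\ell=\lambda^u(\mu)$, and \eqref{usc} gives the claim.
\end{proof}

\noindent{\it Proof of Theorem A.}
Since $\mathcal M(f)$ is compact, Propositions \ref{compact} and \ref{unique} show that a potential with a gap has a unique equilibrium measure, and that it has full support. Apply Corollary \ref{gap}. \qed

\subsection{Exponential tails}
From now on we fix one scheme. Put $Z_n=\sum_{\tau(J)=n}\sup_{[J]}e^\Phi$.

\begin{lemma}\label{tail}
If $\varphi$ has a gap, then $\limsup_{n\to\infty}\frac1n\log Z_n<0$.
\end{lemma}
\begin{proof}
When $Z_n>0$, let $\nu_n$ be the Bernoulli measure on the symbols with $\tau(J)=n$, with weights $Z_n^{-1}\sup_{[J]}e^\Phi$. By (P4), $h(\nu_n)+\nu_n(\Phi)\ge\log Z_n-C$. By \eqref{abramov}, $\mu_n=\mathcal L(\nu_n)$ satisfies
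$$\mu_n(X)=\frac1n,\qquad F_\varphi(\mu_n)\ge P(\varphi)+\frac{\log Z_n-C}n.$$
If the lemma were false, Proposition \ref{compact} would give a subsequence of $(\mu_n)$ converging to an equilibrium measure. This measure would give no mass to the open set $X$, contrary to Proposition \ref{unique}.
\end{proof}

\subsection{Analyticity of the pressure}\mbox{}

\noindent{\it Proof of Theorem B.}
Let $\varphi$ have a gap, let $\varphi'\in\mathcal P$, and put
$$\Pi(s,c)=P_G(\Phi+s\,\overline{\varphi'}\circ\pi-c\tau).$$
Since $|\overline{\varphi'}|\le C\tau$, (P1) and Lemma \ref{tail} show that $\Pi$ is finite near $(0,0)$. By Proposition \ref{shift}(c) it is analytic there, and $\partial_c\Pi(0,0)=-\nu_\Phi(\tau)\ne0$.

Both $P(\varphi+s\varphi')$ and $P_*(\varphi+s\varphi')$ are continuous in $s$. So for small $s$ the potential $\varphi+s\varphi'$ has a gap, and hence an equilibrium measure. Proposition \ref{unique} gives
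$$\Pi\bigl(s,P(\varphi+s\varphi')-P(\varphi)\bigr)=0.$$
By the implicit function theorem, $P(\varphi+s\varphi')$ is analytic near $s=0$. When $b\ne1$ every potential has a gap, and the first assertion follows.

The function $P(t)$ is convex and analytic, so it is strictly convex unless it is affine. If it were affine, the inequalities $h(\mu)-t\lambda^u(\mu)\le P(t)$, $t\in\R$, would force $\lambda^u$ to be constant on $\mathcal M(f)$. But Lemma \ref{horseshoe} provides measures with $\lambda^u(\mu)<\lambda^u(\delta_*)$. \qed

\subsection{Statistical properties}\mbox{}

\noindent{\it Proof of Theorem C.}
Let $\varphi$ have a gap. Then $(f,\mu_\varphi)$ is a factor of the tower map $T$ over $(\sigma,\nu_\Phi)$ with height $\tau$. By Proposition \ref{shift}(a), (P1) and Lemma \ref{tail}, the corresponding one-sided tower has a H\"older logarithmic Jacobian, is aperiodic and has exponential tails.

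Young's theorems \cite[Theorems 3 and 4]{You} apply to such a tower. For $\alpha<1$ close to $1$, let $\|\cdot\|_\alpha$ be the Lipschitz norm for the metric $\alpha^{\text{separation time}}$. Then functions of finite norm satisfy the central limit theorem, and for some $\vartheta_1<1$,
\begin{equation}\label{young}
|\mathrm{Cov}(v\circ T^n,v')|\le C\vartheta_1^n\|v\|_\infty\|v'\|_\alpha.
\end{equation}

We pass to the two-sided tower by the usual approximation. Lift a H\"older function $g$ to it, and partition the tower by level and zeroth symbol. By (P2), there are $\vartheta_2<1$ and functions $g_k$, depending only on the partition elements visited at times $0,\dots,2k$, such that
$$\|g\circ T^k-g_k\|_\infty\le C\vartheta_2^k,\qquad\|g_k\|_\alpha\le C\alpha^{-2k}.$$
We take $\alpha^2>\vartheta_2$, and approximate $g'$ in the same way. By invariance and \eqref{young},
$$|\mathrm{Cov}(g\circ T^n,g')|\le C(\vartheta_2^k+\alpha^{-2k}\vartheta_1^n).$$
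Taking for $k$ the integer part of a small multiple of $n$ proves (1).

For (2), put $e_0=g_0$ and $e_k=g_k-g_{k-1}\circ T$. Then $\|e_k\|_\infty\le C\vartheta_2^k$, $\|e_k\|_\alpha\le C\vartheta_2^k\alpha^{-2k}$ and $g=\sum_ke_k\circ T^{-k}$. The function $\sum_ke_k$ is defined on the one-sided tower and has finite norm. It differs from $g$ by the coboundary of the bounded function $\sum_k\sum_{j=1}^ke_k\circ T^{-j}$. Hence $g$ satisfies the central limit theorem. \qed

\medskip\noindent{\it Proof of Theorem D.}
Proposition \ref{unique} holds for $b=1$. The displayed hypothesis of the theorem says that $\varphi$ has a gap, and this is all that was used above for existence, local analyticity and the statistical properties. For $t\le0$ the gap follows from Corollary \ref{gap}. For $0<t\le t^u$ we have $P(t)\ge0>-t\chi^u_q/2$. \qed

\section*{Appendix: computational proofs}
Here we prove Lemma \ref{horseshoe}. We work in $\C^2$, where square roots can be taken without regard to signs. The orbits we find are bounded, and therefore real by (H1). No constant depends on $M$ or $N$.

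\subsection*{A1. Passages near a saddle}
Let $o\in\{p,q\}$ have eigenvalues $\ell_u,\ell_s$, with $|\ell_u|=e^{\chi^u_o}$ and $|\ell_s|=e^{-\chi^s_o}$. Take holomorphic coordinates at $o$ whose axes are the local invariant manifolds. Then
$$f(x,y)=\bigl(\ell_ux(1+O(|x|+|y|)),\ \ell_sy(1+O(|x|+|y|))\bigr).$$
Fix a small $r>0$. For $n\ge1$ and $(u,v)\in\D_r^2$ there is a unique orbit segment $(x_i,y_i)_{i=0}^n$ in $\D_r^2$ with $x_n=u$ and $y_0=v$, and it depends holomorphically on $(u,v)$. Indeed, the $n$-th graph transform of $\{y=v\}$ is a graph over $\D_r$. We call this segment the \emph{passage} of length $n$ with data $(u,v)$.

Along a passage $|x_i|$ increases and $|y_i|$ decreases geometrically, so $\sum_i(|x_i|+|y_i|)=O(r)$. Hence, uniformly in $n$,
\begin{equation}\label{cross}
x_0=\ell_u^{-n}u(1+O(r)),\qquad y_n=\ell_s^nv(1+O(r)).
\end{equation}
Also, if the passage lies in $\Omega$, the sum of $\phi$ along it is $n\phi(o)+O(1)$.

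For small $r$, Cauchy's estimates and \eqref{cross} give on $\D_{r/2}^2$
$$|\ell_u^n\partial_ux_0|\ge\tfrac12,\qquad|\ell_u^n\partial_vx_0|\le\tfrac12,\qquad|\partial_uy_n|,\,|\partial_vy_n|\le2|\ell_s|^n.$$
Suppose that $Df^n$ sends $(w_1,w_2)$ to $(w_1',w_2')$ along the passage. Then $w_1=\partial_ux_0\,w_1'+\partial_vx_0\,w_2$ and $w_2'=\partial_uy_n\,w_1'+\partial_vy_n\,w_2$. Therefore
\begin{equation}\label{vector}
|w_1'|\le2e^{n\chi^u_o}|w_1|+|w_2|,\qquad|w_2'|\le2e^{-n\chi^s_o}(|w_1'|+|w_2|).
\end{equation}

\subsection*{A2. Orbits with prescribed itineraries}
Along the orbit of tangency, some iterate $f^k$ sends a point $(u_0,0)$ in the chart at $p$ to a point $(0,v_0)$ in the chart at $q$, with $0<|u_0|,|v_0|<r/4$. We call this local map the \emph{fold} and write it as $(A(u,y),B(u,y))$. By (H2), $A(\cdot,0)$ has a double zero at $u_0$. The Morse lemma with a parameter gives
$$A(u,y)=c(y)+g(u,y)^2,\qquad c(0)=0,\quad g(u_0,0)=0,\quad\partial_ug(u_0,0)\ne0.$$
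So for small $x,y$ the equation $A(u,y)=x$ is solved by $u=H(\sqrt{x-c(y)},y)$, with either square root, where $H$ is holomorphic and $H(0,0)=u_0$. Moreover
\begin{equation}\label{fold}
|\partial_uA(u,y)|\le C|A(u,y)-c(y)|^{1/2}.
\end{equation}

If $b<0$ we also use a transverse intersection of $W^u(q)$ and $W^s(p)$, given by (H1). Some iterate $(A_1,B_1)$ of $f$, the \emph{transition}, sends $(u_1,0)$ in the chart at $q$ to $(0,v_1)$ in the chart at $p$, with $0<|u_1|,|v_1|<r/4$. By transversality, $A_1(u,y)=x$ has a holomorphic solution $u=H_1(x,y)$ with $H_1(0,0)=u_1$.

Let $D(z)$ denote the closed disc about $z$ of a fixed small radius. Fix a small $\eta\in(0,1)$. If $b<0$, let $m(n)$ be the least integer $m$ with $e^{-m\chi^s_p}\le\eta e^{-n\chi^u_q}$. If $b>0$, put $m(n)=0$. Given $\underline n\in\{N+1,\dots,N+M\}^\Z$, we look for an orbit made of consecutive \emph{blocks}, the $i$-th of which is as follows.
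\begin{itemize}
\item If $b>0$: the fold, then a passage near $q$ of length $n_i$ with data in $D(u_0)\times D(v_0)$.
\item If $b<0$: the fold, a passage near $q$ of length $n_i$ with data in $D(u_1)\times D(v_0)$, the transition, and a passage near $p$ of length $m(n_{i+1})$ with data in $D(u_0)\times D(v_1)$.
\end{itemize}
Put $\epsilon_i=e^{-n_i\chi^u_q/2}$. The passage just before the $i$-th fold has a length $j$ with
\begin{equation}\label{small}
e^{-j\chi^s_p}\le\eta\,\epsilon_i^2.
\end{equation}
For $b<0$ this is the definition of $m$. For $0<b<1$ it holds once $N$ is large in terms of $M$, because $p=q$ and $\chi^s_q>\chi^u_q$ by \eqref{sum}. This is the only place where $b\ne1$ is used.

Let $\mathcal D$ be the product, over all the passages, of the bidiscs of allowed data. It is compact and convex. Take a point of $\mathcal D$ and two consecutive passages. Let $y$ be the last second coordinate of the earlier passage, and $x$ the initial first coordinate of the later one.

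If the $i$-th fold lies between them, \eqref{cross} and \eqref{small} give, for small $\eta$,
\begin{equation}\label{xy}
C^{-1}\epsilon_i^2\le|x|\le C\epsilon_i^2,\qquad|c(y)|\le|x|/2.
\end{equation}
Thus $x-c(y)$ is a nonvanishing function on a polydisc, and we fix a continuous square root of it. Replace the datum $u$ of the earlier passage by $u'=H(\sqrt{x-c(y)},y)$, and the datum $v$ of the later one by $B(u',y)$. If the transition lies between them, use $u'=H_1(x,y)$ and $B_1(u',y)$ instead.

For large $N$ all the numbers $x,y$ are uniformly small, so these simultaneous replacements define a continuous map of $\mathcal D$ into itself. By the Schauder--Tychonoff theorem it has a fixed point. At a fixed point the passages join up to an orbit of the required form. This orbit is bounded, so it lies in $\Omega$.

\subsection*{A3. Proof of Lemma \ref{horseshoe}}
Let $\Lambda$ be the compact set of initial points of the zeroth blocks of all orbits of the above form, for all $\underline n$. Since the discs are small, along a passage $x_i$ lies in the prescribed disc only at the last step, and $y_i$ only at the first. So a point of $\Lambda$ determines $\underline n$. Advancing by one block is therefore a homeomorphism of $\Lambda$ which has the full shift on $M$ symbols as a factor.

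Choose an ergodic measure $\nu$ on $\Lambda$ which projects to the uniform Bernoulli measure. Let $R\ge N$ be the mean length of a block, and let $\mu\in\mathcal M(f)$ be obtained by spreading $\nu$ along the blocks. The tower over $\Lambda$ has bounded height, so its projection to $\Omega$ is bounded-to-one. Abramov's formula gives $h(\mu)=h(\nu)/R\ge(\log M)/R$.

Let $\bar n$ and $\bar m$ be the means of $n_0$ and $m(n_0)$. By the definitions of $m$ and $\theta$,
\begin{equation}\label{means}
\bar m=\theta R+O(1),\qquad\bar n=(1-\theta)R+O(1).
\end{equation}
By A1, $R\mu(\phi)=\bar m\phi(p)+\bar n\phi(q)+O(1)=R\delta_*(\phi)+O(1)$.

It remains to estimate the exponent. At the start of the $i$-th block use the norm $\|w\|_i=|w_1|+|w_2|/\epsilon_i$, and let $\|w\|_i\le1$. By \eqref{fold} and \eqref{xy}, the components of $w$ after the fold are at most $C\epsilon_i$ and $C$. By \eqref{vector}, after the passage near $q$ they are at most
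$$C/\epsilon_i\quad\text{and}\quad Ce^{-n_i\chi^s_q}/\epsilon_i.$$
If $b<0$, then after the transition and the passage near $p$, of length $m=m(n_{i+1})$, they are at most
$$Ce^{m\chi^u_p}/\epsilon_i\quad\text{and}\quad Ce^{-m\chi^s_p}e^{m\chi^u_p}/\epsilon_i.$$
In both cases \eqref{small} shows that the image $w'$ at the end of the block satisfies
$$\|w'\|_{i+1}\le C\exp\bigl(\tfrac12n_i\chi^u_q+m(n_{i+1})\chi^u_p\bigr).$$
For fixed $M$ and $N$ these norms are uniformly equivalent to the Euclidean one. The ergodic theorem and \eqref{means} now yield
$$R\lambda^u(\mu)\le\tfrac12\bar n\chi^u_q+\bar m\chi^u_p+C\le R\lambda_*+C.$$
This proves the lemma. \qed

\begin{thebibliography}{99}
\bibitem{AI} Z. Arai and Y. Ishii, On parameter loci of the H\'enon family, Comm. Math. Phys. 361 (2018), 343--414.
\bibitem{BLS} E. Bedford, M. Lyubich and J. Smillie, Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents, Invent. Math. 112 (1993), 77--125.
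\bibitem{BS3} E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\C^2$. III: Ergodicity, exponents and entropy of the equilibrium measure, Math. Ann. 294 (1992), 395--420.
\bibitem{BS8} E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\C^2$. VIII: Quasi-expansion, Amer. J. Math. 124 (2002), 221--271.
\bibitem{BS} E. Bedford and J. Smillie, Real polynomial diffeomorphisms with maximal entropy: Tangencies, Ann. of Math. 160 (2004), 1--26; arXiv:math/0103038.
\bibitem{Bow} R. Bowen, Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms, Lecture Notes in Math. 470, Springer, 1975; see also D. Ruelle, Thermodynamic Formalism, Addison-Wesley, 1978.
\bibitem{BCS1} J. Buzzi, S. Crovisier and O. Sarig, Measures of maximal entropy for surface diffeomorphisms, Ann. of Math. 195 (2022), 421--508.
\bibitem{BCS2} J. Buzzi, S. Crovisier and O. Sarig, Strong positive recurrence and exponential mixing for diffeomorphisms, arXiv:2501.07455.
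\bibitem{BuS} J. Buzzi and O. Sarig, Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps, Ergodic Theory Dynam. Systems 23 (2003), 1383--1400.
\bibitem{LeY} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms. II, Ann. of Math. 122 (1985), 540--574.
\bibitem{Lep} R. Leplaideur, Thermodynamic formalism for a family of non-uniformly hyperbolic horseshoes and the unstable Jacobian, Ergodic Theory Dynam. Systems 31 (2011), 423--447.
\bibitem{LY} C. Luo and D. Yang, Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms, arXiv:2602.04275.
\bibitem{MS} N. Makarov and S. Smirnov, On thermodynamics of rational maps. II: Non-recurrent maps, J. London Math. Soc. 67 (2003), 417--432.
\bibitem{MU} R. D. Mauldin and M. Urba\'nski, Graph Directed Markov Systems, Cambridge Tracts in Math. 148, Cambridge Univ. Press, 2003.
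\bibitem{New} S. Newhouse, Continuity properties of entropy, Ann. of Math. 129 (1989), 215--235.
\bibitem{PSZ} Y. Pesin, S. Senti and K. Zhang, Thermodynamics of towers of hyperbolic type, Trans. Amer. Math. Soc. 368 (2016), 8519--8552.
\bibitem{Sar} O. Sarig, Existence of Gibbs measures for countable Markov shifts, Proc. Amer. Math. Soc. 131 (2003), 1751--1758.
\bibitem{ST1} S. Senti and H. Takahasi, Equilibrium measures for the H\'enon map at the first bifurcation, Nonlinearity 26 (2013), 1719--1741.
\bibitem{ST2} S. Senti and H. Takahasi, Equilibrium measures for the H\'enon map at the first bifurcation: uniqueness and geometric/statistical properties, Ergodic Theory Dynam. Systems 36 (2016), 215--255.
\bibitem{T1} H. Takahasi, Equilibrium measures at temperature zero for H\'enon-like maps at the first bifurcation, SIAM J. Appl. Dyn. Syst. 15 (2016); arXiv:1412.8012.
\bibitem{T2} H. Takahasi, Removal of phase transition of the Chebyshev quadratic and thermodynamics of H\'enon-like maps near the first bifurcation, J. Stat. Phys. 164 (2016); arXiv:1603.00591.
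\bibitem{You} L.-S. Young, Recurrence times and rates of mixing, Israel J. Math. 110 (1999), 153--188.
\end{thebibliography}
\end{document}
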